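\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{reducedmaintheorem}{Reduced Main Theorem}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}_*}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}

\title[A criterion for wild attractors]{A combinatorial criterion for wild attractors of unimodal interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a class of non-renormalizable combinatorial types, including all those with a monotone unbounded kneading map, we give a necessary and sufficient condition for a wild attractor to exist for some, or equivalently for every sufficiently large, critical order. In the appendix we answer a question of Li and Shen in the negative: a bound on the number of children of nice intervals need not produce a wild attractor, whatever the critical order.
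\end{abstract}

\maketitle

\section{Introduction}
This paper asks which combinatorial types of unimodal maps can carry a wild attractor. We work in the class $\cA$ of \cite{LS}. It consists of the continuous maps $f:[0,1]\to[0,1]$ with $f(0)=f(1)=0$ which increase up to a point $c$ and decrease after it, are $C^3$ with non-zero derivative away from $c$, have only hyperbolic repelling periodic points, and are non-flat. Non-flatness means that $f$ has the form $x\mapsto-|x|^\ell$ in suitable $C^3$ coordinates at $c$ and $f(c)$. The real number $\ell>1$ is the {\em critical order}.

If $f\in\cA$ is non-renormalizable, a topologically generic orbit is dense in $[f^2(c),f(c)]$. By \cite{BL,K,SV}, either the same holds for Lebesgue almost every orbit, or $\omega(c)$ is a Cantor set and $\omega(x)=\omega(c)$ for almost every $x$. In the second case $\omega(c)$ is called a {\em wild attractor}.

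An integer $n\ge1$ is a {\em cutting time} if $f^n$ maps a maximal interval of monotonicity with endpoint $c$ over $c$. The cutting times $1=S_0<S_1<\cdots$ satisfy $S_k-S_{k-1}=S_{Q(k)}$ with $0\le Q(k)<k$, and we set $Q(0)=0$. The {\em kneading map} $Q$ determines $f\in\cA$ up to topological conjugacy. We call $Q$ {\em regular} if $f$ is non-renormalizable, $Q(k)\to\infty$, and
\begin{equation}\label{eq:reg}
Q^2(k)+2\le Q(k+1)\le k-1\quad\text{for all large }k,
\end{equation}
where $Q^2=Q\circ Q$. Recall that $f$ is renormalizable if and only if there is $k\ge1$ with $Q(j)\ge k$ for all $j>k$; see \cite{BB}. So if $f$ is non-renormalizable and $Q$ is non-decreasing and unbounded, then $Q(k)\le k-2$ for $k\ge2$, and $Q$ is regular.

Our criterion compares two quantities read off from $Q$. Put $Q_*(k)=\min_{j\ge k}Q(j)$ and define the {\em depth} of $k$ by
$$h(k)=\min\{n\ge0: Q_*^n(k)=0\}.$$
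For $r\ge0$, let $P_r(k)$ be the number of integer sequences $(i_0,\ldots,i_r)$ with
$$1\le i_0\le k\quad\text{and}\quad Q^2(i_s)\le i_{s+1}\le Q(i_s+1)\ \text{ for }0\le s<r.$$

\begin{maintheorem}
For a regular kneading map $Q$, the following are equivalent.
\begin{enumerate}
\item Some $f\in\cA$ with kneading map $Q$ has a wild attractor.
\item There is $\ell_0$ such that every $f\in\cA$ with kneading map $Q$ and critical order $\ell\ge\ell_0$ has a wild attractor.
\item There is $C\ge1$ such that $P_r(k)\le C^{r+1}h(k)$ for all $r\ge0$ and $k\ge1$.
\end{enumerate}
Moreover, $\ell_0$ can be chosen to depend only on $C$.
\end{maintheorem}

The existence of wild attractors was asked by Milnor \cite{Mi}. There are none when $\ell\le2$ \cite{L,S}. The first examples, Fibonacci maps of large order, are due to Bruin, Keller, Nowicki and van Strien \cite{BKNS}; see \cite{DG} for explicit orders. The closest earlier result is that of Bruin \cite{B}. Under a lower bound on $Q(k+1)-Q^2(k)$ as in \eqref{eq:reg}, he proved existence for large $\ell$ when $k-Q(k)$ is bounded. He also gave conditions which exclude wild attractors. Further families of examples are constructed in \cite{LS,AC}. If $k-Q(k)\le N$, then $h(k)\ge k/N$ and $P_r(k)\le(2N+1)^rk$, so (3) holds. The second inequality in \eqref{eq:reg} is used only in the proof of (1)$\Rightarrow$(3).

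Li and Shen \cite{LS} pointed out that no necessary and sufficient condition was in sight, and proposed a candidate for a sufficient one. They asked whether, for each $N$, a map of large critical order must have a wild attractor when every nice interval has at most $N$ children. (These terms are recalled in \S\ref{sec:nec}.) For large $N$ the answer is no.

\begin{thm}\label{thm:children}
There are a regular kneading map $Q$ and an integer $N$ such that, for every $f\in\cA$ with kneading map $Q$, each nice interval has at most $N$ children and $f$ has no wild attractor.
\end{thm}

We do not treat kneading maps which violate \eqref{eq:reg}, such as those with long saddle-node cascades. Outside Bruin's class even bounded combinatorics is only partly understood; see \cite{LW} and the discussion in \cite{J}.

\medskip\noindent{\bf Random kneading maps.}
The following family shows how far condition (3) is from boundedness of $k-Q(k)$. Given integers $N_1,N_2,\ldots\ge2$, put $k_0=0$, $k_1=1$, $k_{n+1}=k_n+N_n$, and
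$$Q(k)=k_{n-1}\quad\text{for }k_n\le k<k_{n+1}.$$
This is a non-decreasing regular kneading map, and $h(k)=n$ for $k_n\le k<k_{n+1}$.

\begin{thm}
Let the $N_n$ be independent and identically distributed. If their mean is finite, then almost surely $Q$ gives a wild attractor for all large critical orders. If it is infinite, then almost surely $Q$ gives none for any order.
\end{thm}
\begin{proof}
We have $P_0(k_n)/h(k_n)=k_n/n$, so the second claim follows from the law of large numbers. Suppose the mean $\bar N$ is finite, and extend $(N_n)$ to a two-sided independent sequence. In a sequence counted by $P_r$, the depth falls by $0$, $1$ or $2$ at each step. It stays at a value $n\ge1$ only in the step from $k_{n+1}-1$ to $k_n$. Hence
$$P_r(k)\le3^r\sum_{n=1}^{h(k)}N_nN_{n-1}\cdots N_{n-2r}.$$
For $0<\eta<\bar N^{-2}$, the variables $\sum_r\eta^rN_n\cdots N_{n-2r}$ are stationary and integrable. Their averages are almost surely bounded, which gives (3).
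\end{proof}

\section{Cutting times and weights}
In this section we deduce the Main Theorem from a geometric criterion, the Reduced Main Theorem, and from a combinatorial estimate of the geometry, Proposition~\ref{prop:compare}.

\subsection{Notations and terminologies}
From now on $f\in\cA$ has order $\ell$ and a regular kneading map $Q$. After a $C^3$ conjugacy we may assume that $c=0$ and that $f(x)=\psi(|x|^\ell)$ near $0$, where $\psi$ is a local diffeomorphism. Statements about indices are made for all large indices, and how large may depend on $f$. An {\em absolute} constant is independent of $f$, $Q$ and $\ell$.

Since $f$ has no wandering intervals \cite[Chapter IV]{MS}, there is no interval on which all iterates are monotone. Moreover, the contraction principle holds: if $f^n(T)$ is short, then so is the interval $T$, uniformly in $n$. Since $Q(k)\to\infty$, the point $0$ is recurrent and $\omega(0)$ is a Cantor set \cite{B,BB}.

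Let $z_k\downarrow0$ be the closest precritical points. Thus $f^{S_k}(z_k)=0$, and no point of $(0,z_k)$ reaches $0$ in fewer than $S_{k+1}$ steps. Put $A_k=(z_k,z_{k-1})$ and $d_k=f^{S_k}(0)$. The map $f^{S_k}$ is monotone on $[0,z_{k-1}]$, and
\begin{equation}\label{eq:basic}
f^{S_k}(z_{k-1})=d_{Q(k)},\qquad |f^{S_k}(z_{k+1})|=z_{Q(k+1)},\qquad |d_k|\in A_{Q(k+1)}.
\end{equation}
Together with \eqref{eq:reg}, this gives
\begin{equation}\label{eq:order}
|d_k|<z_{j+1}<z_j<|d_j|\qquad\text{for }j=Q^2(k).
\end{equation}
Let $H_n$ be the maximal interval around $f(0)$ on which $f^{n-1}$ is monotone, and let $M_k=f^{S_k-1}(H_{S_k})$. Then $\phi_k=f^{S_k-1}\circ\psi$ maps a neighborhood of $0$ diffeomorphically onto $M_k$.

\begin{lem}\label{lem:ends}
The endpoints of $M_k$ are $d_{Q(k)}$ and $d_{Q^2(k)}$. The points $d_{Q(k)}$, $0$, $d_k$, $d_{Q^2(k)}$ lie in this order or its reverse.
\end{lem}
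\begin{proof}
One endpoint of $H_{S_k}$ is $f(z_{k-1})$, with image $d_{Q(k)}$. Let $\beta_k$ be the image of the other, and put $q=Q(k)$. We have $\phi_k=f^{S_q}\circ\phi_{k-1}$ and $|d_{k-1}|\in A_q$. If $|\beta_{k-1}|\ge z_{q-1}$, then $\beta_k=f^{S_q}(z_{q-1})=d_{Q^2(k)}$. In that case $|\beta_k|>z_{Q(k+1)-1}$ by \eqref{eq:reg} and \eqref{eq:order}, so the same case occurs at all later steps. Otherwise $H_{S_k}$ and $H_{S_{k-1}}$ share their second endpoint. This cannot go on forever, since no interval has all its iterates monotone.
\end{proof}

We measure position by $t(x)=-\ell\log|x|$, and write
$$t_k=t(z_k),\qquad a_k=t_k-t_{k-1},\qquad \tau_k=t(d_k),\qquad \delta_k=t_{Q(k+1)}-\tau_k.$$
Thus $0<\delta_k<a_{Q(k+1)}$. For a sequence $(u_k)$ and a range of integers $J=[i,i']$, we write $u(J)=u[i,i']=\sum_{k\in J}u_k$.

The depth $h$ is non-decreasing, tends to infinity, and satisfies $h(Q(k))\ge h(k)-1$ and $h(k+1)\le h(k)+1$. Let $k_n$ be the least index of depth $n$. Since $Q_*(k_{n+1}-1)<k_n\le Q_*(k_{n+1})$, we have
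\begin{equation}\label{eq:kn}
Q(k_{n+1}-1)\le k_n-1.
\end{equation}

\subsection{Weights}
For $0<\eps<1$, put $W_k=\sum_{r\ge0}\eps^rP_r(k)$ and $w_k=W_k-W_{k-1}$. The series converges because the sequences counted by $P_r$ are non-increasing. Splitting off their first term gives
\begin{equation}\label{eq:w}
w_k=1+\eps\, w[Q^2(k),Q(k+1)].
\end{equation}

\begin{prop}\label{prop:compare}
{\rm(i)} There is $\eps>0$ such that $W_k=O(t_k)$.

{\rm(ii)} For each $\eps\in(0,1)$ there is $C_\eps$, depending only on $\eps$, such that if $\ell\ge C_\eps$, then $t_k\le C_\eps W_k\log\ell$ for all large $k$.
\end{prop}

\begin{reducedmaintheorem}
{\rm(i)} If $f$ has a wild attractor, then $t_k=O(h(k))$.

{\rm(ii)} For each $C_0\ge1$ there is $\ell_0$, depending only on $C_0$, with the following property. If $\ell\ge\ell_0$ and
\begin{equation}\label{eq:hyp}
k\le C_0h(k),\qquad t_k\le C_0h(k)\log\ell\qquad\text{for all large }k,
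\end{equation}
then $f$ has a wild attractor.
\end{reducedmaintheorem}

\begin{proof}[Proof of the Main Theorem]
For each $\ell>1$ the family $a(1-|2x-1|^\ell)$ is full \cite[\S II.4]{MS}, so it contains a map with kneading map $Q$. This map has negative Schwarzian derivative and a recurrent non-periodic critical point, so it lies in $\cA$. Hence (2) implies (1).

If (1) holds, parts (i) of the two statements above give $\eps^rP_r(k)\le W_k=O(h(k))$ for some $\eps>0$. This is (3).

If (3) holds, take $\eps=1/(2C)$, so that $k\le W_k\le2Ch(k)$. By Proposition~\ref{prop:compare}(ii), for $\ell\ge C_\eps$ the bounds \eqref{eq:hyp} hold with $C_0$ depending only on $C$. This gives (2).
\end{proof}

\subsection{Idea of proof of the Reduced Main Theorem}
Part (i) comes from the ``empty space'' estimates of \cite{LS}, applied to the nest of last children. This nest is a simplified form of the enhanced nest of \cite{KSS}.

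For part (ii) we view an induced map as a random walk, as in \cite{BKNS,B}. Their mechanism is that forward jumps have a heavy tail, which produces a drift of order $\log\ell$; see also \cite{LSw}. They rely on bounded geometry, which fails here. Two facts replace it.
\begin{itemize}
\item Each cutting time contributes to $t_k$ roughly the logarithm of the nearby $t$-lengths. As a result, $j$ consecutive depths have $t$-length $O(j\log j)$ in geometric mean, uniformly in $\ell$, for $j$ up to any fixed bound.
\item The walk loses at most two depths in a step, and it jumps forward over a $t$-length $s$ with probability about $1/s$. Since $\sum 1/(j\log j)$ diverges, Jensen's inequality shows that it is transient.
\end{itemize}
The estimates are proved in \S\ref{sec:real}, Proposition~\ref{prop:compare} in \S\ref{sec:compare}, and the Reduced Main Theorem in \S\ref{sec:reduced}.

\section{Real bounds}\label{sec:real}
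In this section we bound the gaps $a_k$ in terms of earlier gaps. The main results are Lemma~\ref{lem:upper}, whose constants are absolute, and Lemma~\ref{lem:lower}.

\subsection{Preliminaries}
We use the one-sided Koebe principle in the form of \cite[Proposition 1]{BRSS}.

\begin{thm}
There is $\eta(f)>0$ with the following property. Let $f^s$ map an interval diffeomorphically onto an interval $M$ with $|M|<\eta(f)$, and let $\rho$ be the modulus of the derivative of the inverse map. If $\alpha\in\overline M$ and $x$ lies between $\alpha$ and $x'\in M$, then
$$0.9\,\rho(x)|x-\alpha|^2\le\rho(x')|x'-\alpha|^2.$$
\end{thm}

As $|M_k|\to0$ and $|H_{S_k}|\to0$, the same holds for $\phi_k$ with $1/2$ in place of $0.9$. Let $\mu=\rho\,dx$, and let $\nu_\alpha=|x-\alpha|^{-2}dx$, so that
$$\nu_\alpha[x,x']=\frac{|x-x'|}{|x-\alpha|\,|x'-\alpha|}$$
when $x,x'$ are on the same side of $\alpha$. Integrating, we find that for points $x_1,x_2,x_3,\alpha$ lying in this order or its reverse,
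\begin{equation}\label{eq:K}
\frac{\mu[x_2,x_3]}{2\nu_\alpha[x_2,x_3]}\le\rho(x_2)|x_2-\alpha|^2\le\frac{2\mu[x_1,x_2]}{\nu_\alpha[x_1,x_2]}.
\end{equation}
We write $\rho_k,\mu_k$ for the density and measure associated with $\phi_k$. When $k$ is fixed, we put
$$G=|d_{Q(k)}|,\qquad B=|d_{Q^2(k)}|,\qquad D=|d_k|,\qquad Z=z_{Q(k+1)},$$
and orient the line so that $M_k=(-G,B)$ and $d_k=D$. By \eqref{eq:basic},
\begin{equation}\label{eq:mass}
\mu_k[-G,D]=z_{k-1}^\ell,\qquad\mu_k[0,D]=z_k^\ell,\qquad\mu_k[Z,D]=z_{k+1}^\ell.
\end{equation}

\begin{lem}\label{lem:space}
For large $k$ we have $B-D\ge B/(20\ell)$.
\end{lem}
\begin{proof}
Let $R_k=\ell\log(B/D)>0$. By \eqref{eq:K} for the points $0,Z,D,B$,
$$e^{a_{k+1}}-1=\frac{\mu_k[0,Z]}{\mu_k[Z,D]}\ge\frac{Z(B-D)}{4B(D-Z)}=\frac{1-e^{-R_k/\ell}}{4(e^{\delta_k/\ell}-1)}.$$
Let $j=Q^2(k)$. By \eqref{eq:order}, $R_k>t_{j+1}-\tau_j\ge a_{j+1}+\delta_j$. If $R_k\le1$, the displayed inequality for the index $j$ gives
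$$R_k^2\ge4a_{j+1}\delta_j\ge\min(R_j,1)/8.$$
So $x_k=8\min(R_k,1)$ satisfies $x_k^2\ge x_{Q^2(k)}$ in all cases. Hence $x_k$ is bounded away from zero, and since $Q(k)\to\infty$ we get $\liminf x_k\ge1$. Thus $R_k\ge1/10$ for large $k$.
\end{proof}

\subsection{Upper bounds}
For $s\ge0$, put
$$E(s)=\ell(e^{s/\ell}-1),\qquad\Theta(s)=\log\big(2+\min(s,\ell)\big)+s/\ell.$$
The function $\Theta$ is increasing and subadditive, $\Theta\ge\log2$, and $E\le e^\Theta$. Define
$$J_k=\big[\min(Q^4(k),Q^4(k+1)),\ \max(Q(k),Q(k+1))\big],\qquad b_k=a(J_k).$$

\begin{lem}\label{lem:upper}
There is an absolute constant $C$ such that, for large $i\le i'$ and large $k$,
\begin{align}
a[i,i']&\le C\sum_{k=i-1}^{i'}\Theta(b_k),\label{eq:upper}\\
E(\delta_k)&\ge e^{-C\Theta(b_{k+1})}.\label{eq:delta}
\end{align}
\end{lem}
\begin{proof}
Put $\sigma_k=\log(\ell|\phi_k'(0)|/|d_k|)$, so that $e^{-\sigma_k}=\rho_k(D)D/\ell$. We apply \eqref{eq:K} at $x_2=D$, first with $\alpha=B$ and then with $\alpha=0$. By \eqref{eq:mass} and Lemma~\ref{lem:space},
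$$z_k^\ell\ge\frac{\rho_k(D)D(B-D)}{2B}\ge\frac{e^{-\sigma_k}}{40},\qquad
z_{k+1}^\ell\le\frac{2\rho_k(D)D(D-Z)}{Z}=2e^{-\sigma_k}E(\delta_k).$$
That is,
\begin{equation}\label{eq:sigma}
t_k\le\sigma_k+\log40,\qquad\sigma_k\le t_{k+1}+\log(2E(\delta_k)).
\end{equation}

Next let $0<x<z_k$, $y=|f^{S_k}(x)|$ and $s=t(y)-\tau_k$. By \eqref{eq:K} with $x_2=y$ and $\alpha=B$,
$$x^\ell=\mu_k[y,D]\le2\rho_k(y)\frac{(B-y)(D-y)}{B-D}.$$
Since $D-y\le D\min(1,s/\ell)$, Lemma~\ref{lem:space} gives
\begin{equation}\label{eq:link}
\frac{x|(f^{S_k})'(x)|}{y}=\frac{\ell x^\ell}{y\rho_k(y)}\le2E(s)\big(1+20\min(s,\ell)\big)\le40e^{2\Theta(s)}.
\end{equation}

Now let $q=Q(k)$, $j=Q(q)$ and $x=|d_{k-1}|\in A_q$. By the chain rule,
$$\sigma_k-\sigma_{k-1}=\log\frac{x|(f^{S_q})'(x)|}{|d_k|},\qquad f^{S_q}=f^{S_j}\circ f^{S_{q-1}}.$$
The point $x'=|f^{S_{q-1}}(x)|$ lies in $(0,z_j)$. Since
$$|f^{S_j}(x')|=|d_k|<z_j\le|f^{S_j}(z_{j+1})|,$$
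we have in fact
\begin{equation}\label{eq:xprime}
z_{j+1}<x'<z_j.
\end{equation}
Apply \eqref{eq:link} to both factors of $f^{S_q}$. The two values of $s$ are
$$t(x')-\tau_{q-1}\le a_j+a_{j+1},\qquad\tau_k-\tau_j\le a[Q(j+1),Q(k+1)].$$
Both are at most $b_k$, because $Q(j+1)\ge Q^4(k)$. Hence
\begin{equation}\label{eq:incr}
\sigma_k-\sigma_{k-1}\le C\Theta(b_k).
\end{equation}
By \eqref{eq:sigma}, $a[i,i']\le\sigma_{i'}-\sigma_{i-2}+\log(80E(\delta_{i-2}))$, and $\delta_{i-2}\le a_{Q(i-1)}\le b_{i-1}$. This proves \eqref{eq:upper}. Also by \eqref{eq:sigma}, $80E(\delta_k)\ge e^{\sigma_k-\sigma_{k+1}}$, so \eqref{eq:incr} proves \eqref{eq:delta}.
\end{proof}

\subsection{Lower bounds}
A single gap $a_k$ can be tiny, but only when $|d_k|$ is much larger than $|d_{k-1}|$. The next lemma expresses this in a form that telescopes. It is the only place where the second inequality in \eqref{eq:reg} is used.

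\begin{lem}\label{lem:lower}
There are $\lambda,\theta>0$, depending only on $\ell$, such that for large $k$,
$$\lambda a_k\ge\tau_k-\tau_{k-1}+\theta\big(1+a[Q^2(k),Q(k)]\big).$$
\end{lem}
\begin{proof}
Let $q=Q(k)$, $j=Q(q)$, $L=t_q-t_{j-1}$ and
$$\Delta_k=\tau_k-\max(\tau_q,\tau_j)=\ell\log\frac{\min(G,B)}{D}.$$
By Lemma~\ref{lem:space},
$$\chi:=\frac{\nu_B[-G,0]}{\nu_B[0,D]}=\frac{G(B-D)}{D(G+B)}\ge\frac{e^{\Delta_k/\ell}}{40\ell}.$$
The interval $(-G,B)$ is contained in both $M_k$ and $M_q$. We have $\mu_q[-G,0]=z_q^\ell$ and $\mu_q[-G,D]=|d_{k-1}|^\ell$. So \eqref{eq:K}, applied to $\mu_k$ and to $\mu_q$, gives
\begin{equation}\label{eq:chi}
e^{a_k}-1\ge\chi/4,\qquad e^{\delta_{k-1}}-1\le4/\chi.
\end{equation}
Write $\Delta^\pm=\max(\pm\Delta,0)$. For some $C_1=C_1(\ell)$ we obtain
$$\Delta_k^+\le\ell a_k+C_1,\qquad\delta_{k-1}\le\Delta_k^-+C_1.$$
As $t_q=\tau_{k-1}+\delta_{k-1}$, the second bound yields
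\begin{equation}\label{eq:low1}
\tau_k-\tau_{k-1}+t_q-\max(\tau_q,\tau_j)\le\Delta_k^++C_1.
\end{equation}

By \eqref{eq:reg}, $\tau_i<t_{i-1}$ for all large $i$. We claim that
\begin{equation}\label{eq:low2}
L\le(\ell+1)\big(t_q-\max(\tau_q,\tau_j)\big)+C_1.
\end{equation}
This is clear if $\tau_q\le t_{j-1}$. Otherwise the maximum equals $\tau_q$, and the claim follows from
$$\tau_q-t_{j-1}\le\Delta_q\le\ell a_q+C_1\le\ell(t_q-\tau_q)+C_1.$$

Since $\tau_{k-1}>t_{q-1}>\max(\tau_q,\tau_j)$, we also have $\tau_k-\tau_{k-1}\le\Delta_k$. Insert \eqref{eq:low2} in \eqref{eq:low1} and average the result with this inequality:
$$\tau_k-\tau_{k-1}+1+\frac{L}{2(\ell+1)}\le\frac{\Delta_k+\Delta_k^+}{2}+C_1+1.$$
If $\Delta_k\le-2C_1-2$, the right side is not positive. Otherwise \eqref{eq:chi} bounds $a_k$ from below by a constant depending on $\ell$, and the right side is at most $\ell a_k+2C_1+1\le\lambda a_k$.
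\end{proof}

\section{Comparison of gaps with weights}\label{sec:compare}
In this section we prove Proposition~\ref{prop:compare}. Both parts come from one combinatorial lemma, applied once to the gaps and once to the weights.

Call a range $[i,i']$ {\em closed} if $i\le Q(i'+1)$. Each $J_k$ is closed: its right endpoint is $Q(k')$ with $k'\in\{k,k+1\}$, and $Q(Q(k')+1)\ge Q^3(k')\ge Q^4(k')$ by \eqref{eq:reg}.

\begin{lem}\label{lem:dom}
Let $(U_k)$ be a sequence with increments $u_k=U_k-U_{k-1}>0$, and put $L_k=u[Q^2(k),Q(k)]$. Suppose there are $\lambda,\theta>0$ and numbers $\pi_k\in[U_{Q(k+1)-1},U_{Q(k+1)}]$ such that, for large $k$,
\begin{equation}\label{eq:tele}
\lambda u_k\ge\pi_k-\pi_{k-1}+\theta(1+L_k).
\end{equation}
Then there is $C=C(\lambda,\theta)$ such that every closed range $J=[i,i']$ with $i$ large satisfies
$$\sum_{k=i-1}^{i'}\big(1+u(J_k)\big)\le Cu(J).$$
\end{lem}
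\begin{proof}
Let $p\in J$ and sum \eqref{eq:tele} over $[p,i']$. Since $\pi_{i'}\ge U_{i-1}$ and $\pi_{p-1}\le U_{Q(p)}$,
$$\theta\sum_{k=p}^{i'}(1+L_k)+U_{i-1}-U_{Q(p)}\le\lambda u(J).$$
For $p=i$ we have $U_{Q(p)}\le U_{i-1}$, so
\begin{equation}\label{eq:d1}
\sum_{k\in J}(1+L_k)\le Cu(J).
\end{equation}
For every $p\in J$ it follows that
\begin{equation}\label{eq:d2}
u[Q^2(p),i']=u(J)+(U_{i-1}-U_{Q(p)})+L_p\le Cu(J).
\end{equation}

Apply \eqref{eq:d2} to the closed range $[Q^2(k),Q(k)-1]$ and its left endpoint. This gives $u[Q^4(k),Q(k)]\le CL_k$. Since $Q(k+1)\ge Q^4(k)$, the range $J_k$ is covered by
$$[Q^4(k),Q(k)],\qquad[Q^4(k+1),Q(k+1)],\qquad[Q(k)+1,Q(k+1)-1].$$
If the last of these is non-empty, its weight is at most $\pi_k-\pi_{k-1}\le\lambda u_k$. Hence
$$u(J_k)\le C(L_k+L_{k+1}+u_k).$$
By \eqref{eq:d2} with $p=Q(i'+1)\in J$, we have $L_{i'+1}\le Cu(J)$. With \eqref{eq:d1}, this shows that $\sum_{k\in J}(1+u(J_k))\le Cu(J)$. Finally, apply this bound to $[i-1,i']$. That range is closed, and its weight is at most $Cu(J)$ by \eqref{eq:d2} with $p=i$.
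\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Lemma~\ref{lem:dom} applies to $U_k=t_k$ with $\pi_k=\tau_k$, by Lemma~\ref{lem:lower}. It applies to $U_k=W_k$ with $\pi_k=W_{Q(k+1)}$, $\lambda=1/\eps$ and $\theta=1$, by \eqref{eq:w}.

Put $v_k=w(J_k)$, and let $J_k^-$ be $J_k$ with one more index on the left. Note that $J_k^-\subset[0,k]$ and $\min J_k^-\to\infty$. So if a positive sequence satisfies $x_k\le K+\frac12\max_{J_k^-}x_i$ for large $k$, then it is bounded and $\limsup x_k\le2K$.

(i) By \eqref{eq:w}, $w_i\le1+\eps v_i$. Lemma~\ref{lem:dom} for the gaps gives
$$v_k\le\sum_{i\in J_k}(1+\eps v_i)\le C\Big(1+\eps\max_{i\in J_k}\frac{v_i}{b_i}\Big)b_k,$$
where $C\ge1$ is independent of $\eps$. For $\eps=1/(2C)$, the ratio $v_k/b_k$ is therefore bounded. Fix a large $i_0$. The range $[i_0,k]$ is closed for large $k$, so
$$W_k\le O(1)+\sum_{i=i_0}^k(1+\eps v_i)=O\Big(\sum_{i=i_0}^k(1+b_i)\Big)=O(t_k).$$

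(ii) Let $\ell\ge2$. By \eqref{eq:upper} and Lemma~\ref{lem:dom} for the weights,
$$b_k\le C\sum_{i\in J_k^-}\Big(\log(2+\ell)+\frac{b_i}{\ell}\Big)\le C'\Big(\log\ell+\frac1\ell\max_{i\in J_k^-}\frac{b_i}{v_i}\Big)v_k,$$
where $C'$ depends only on $\eps$. If $\ell\ge2C'$, it follows that $b_k\le3C'v_k\log\ell$ for large $k$. Applying \eqref{eq:upper} and Lemma~\ref{lem:dom} to $[i_0,k]$, we get $t_k\le O(1)+C''W_k\log\ell$, where $C''$ depends only on $\eps$.
\end{proof}

\section{Proof of the Reduced Main Theorem}\label{sec:reduced}

\subsection{The necessary condition}\label{sec:nec}
An open interval $T\ni0$ is {\em nice} if the orbit of $\partial T$ never enters $T$. A {\em child} of $T$ with {\em transition time} $s$ is a component $T'\ni0$ of $f^{-s}(T)$ such that $f^{s-1}$ maps a neighborhood of $f(T')$ diffeomorphically onto $T$. Children are nice and symmetric. The first child is the domain of the first return map which contains $0$.

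An interval $T'$ is {\em $\kappa$-well inside} $T$ if both components of $T\setminus T'$ have length at least $\kappa|T'|$. A nice interval is {\em $\kappa$-nice} if all its return domains are $\kappa$-well inside it.

Assume that $f$ has a wild attractor. We need the following facts about small symmetric nice intervals $T$ and their children $T'$, quoted from \cite{LS}.
\begin{itemize}
\item[(a)] $T$ has finitely many children. The return time of $0$ to $T'$ is at least the transition time of $T'$. (Proposition 2.1 and Lemma 3.4.)
\item[(b)] There is $\kappa_0>0$ such that every child other than the first is $\kappa_0$-well inside $T$. (Lemma 3.6.)
\item[(c)] If $T'$ is $\kappa$-well inside $T$, then $T'$ is $\kappa'$-nice for some $\kappa'=\kappa'(\kappa)>0$. For large $\kappa$, the number $\kappa'$ is at least a constant times a positive power of $\kappa$. (Lemma 3.5.)
\item[(d)] There is a number $\xi(T)\in(0,1]$, the empty space of $T$, which tends to $0$ with $|T|$. If $T$ is $\kappa$-nice, then
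$$\xi(T')\ge\frac{(1-\eta)\,\xi(T)}{\xi(T)+\eta},$$
where $\eta=\eta(\kappa)\in(0,1)$ and $\eta=O(\kappa^{-1/\ell})$ as $\kappa\to\infty$. (Lemma 4.1 and Proposition 4.5.)
\end{itemize}
Since $f$ is non-renormalizable, the critical orbit enters a return domain of $T$ other than the first child. Its first such entry produces a second child. Let $\Gamma(T)$ be the child with the largest transition time, so that (b) applies to $\Gamma(T)$. The next proposition does not use the regularity of $Q$.

\begin{prop}\label{prop:nest}
For every small symmetric nice interval $T$, we have $\log(1/|\Gamma^n(T)|)=O(n)$.
\end{prop}
\begin{proof}
Put $T_n=\Gamma^n(T)$, $\xi_n=\xi(T_n)$ and $\lambda_n=|T_{n-1}|/|T_n|$. By (b), (c) and (d), there are constants $\eta_*<1$, $C$ and $\alpha>0$, and numbers $\eta_n\le\min(\eta_*,C\lambda_n^{-\alpha})$, such that
$$\frac1{\xi_{n+1}}\le\frac{1+\eta_n/\xi_n}{1-\eta_*}.$$
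The left side tends to infinity, so $\eta_n/\xi_n\ge1$ for large $n$. For these $n$ we get $\xi_{n+1}\ge c_1\lambda_n^\alpha\xi_n$ with a constant $c_1>0$. As $\xi_n\le1$, it follows that $\log(\lambda_1\cdots\lambda_n)=O(n)$.
\end{proof}

\begin{lem}\label{lem:gamma}
Let $k$ be large, let $Q(k)\le p$, and let $T\subset(-z_p,z_p)$ be a symmetric nice interval. Then $\Gamma^2(T)\subset(-z_k,z_k)$.
\end{lem}
\begin{proof}
We first show that $T$ has a child with transition time at least $S_k$. Put $j=Q^2(k)<p$. Both endpoints of $M_k$ have modulus larger than $z_{Q(k)}$, so $T\subset M_k$. If $d_k\in T$, we are done.

Otherwise let $V$ be the domain of the first entry map to $T$ which contains $d_k$, and let $r$ be its entry time. Then $0\notin V$ and $f^r:V\to T$ is a diffeomorphism. Suppose $V\not\subset M_k$. By Lemma~\ref{lem:ends} and \eqref{eq:order}, $V$ contains points of modulus $z_j$ and $z_{j+1}$. The first gives $r\le S_j$. Then $f^r(z_{j+1})$ is a non-zero point of $T\subset(-z_j,z_j)$ which reaches $0$ in fewer than $S_{j+1}$ steps. This is impossible. So $V\subset M_k$, and $T$ has a child with transition time $S_k+r$.

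By (a), the first child of $\Gamma(T)$ has transition time at least $S_k$. So $\Gamma^2(T)$ has transition time larger than $S_k$, and cannot contain $\pm z_k$.
\end{proof}

\begin{proof}[Proof of part {\rm(i)} of the Reduced Main Theorem]
Fix a large $n_0$ and a symmetric nice interval $T$ of radius at most $z_{k_{n_0}-1}$. By \eqref{eq:kn} and Lemma~\ref{lem:gamma}, the radius of $\Gamma^{2(n-n_0)}(T)$ is at most $z_{k_n-1}$ for all $n\ge n_0$. Proposition~\ref{prop:nest} gives $t_{k_n-1}=O(n)$. Since $k\le k_{h(k)+1}-1$, we conclude that $t_k=O(h(k))$.
\end{proof}

\subsection{The sufficient condition}
Assume \eqref{eq:hyp}. Below, $C$ denotes absolute constants, while $C_1,C_2,C_3$ depend only on $C_0$. Put
$$s_{n,j}=t_{k_n}-t_{k_{n-j}}.$$
For a non-negative sequence $(x_n)$, let $\Av x_n$ be the upper limit of its Ces\`aro averages. It is unchanged by shifts of $n$. Define $\gamma_j=\Av\Theta(s_{n,j})$.

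\begin{lem}\label{lem:average}
If $j\ge5$ and $C_0j\log\ell\le\ell$, then $\gamma_j\le\log(C_1j\log j)$.
\end{lem}
\begin{proof}
By \eqref{eq:hyp}, $\Av(k_n-k_{n-j})\le C_0j$ and $\Av s_{n,j}\le C_0j\log\ell\le\ell$. In particular $\gamma_j$ is finite. For $k_{n-j}\le k\le k_n$ we have $J_k\subset[k_{n-j-4},k_n]$, so $b_k\le s_{n,j+5}$. By \eqref{eq:upper},
$$2+s_{n,j}\le C(k_n-k_{n-j}+1)\,\Theta(s_{n,j+5}).$$
Take logarithms, average, and use Jensen's inequality:
$$\gamma_j\le1+\Av\log(2+s_{n,j})\le1+\log\big(C(C_0j+1)\gamma_{j+5}\big).$$
Subadditivity of $\Theta$ gives $\gamma_{j+5}\le\gamma_j+\gamma_5\le2\gamma_j$. Hence $e^{\gamma_j}\le C_2j\gamma_j$. This implies $\gamma_j\le2\log(C_2j)$, and substituting this bound on the right proves the lemma.
\end{proof}

We now define the random walk. Let $F=|f^{S_i}|$ on $A_i$, and let $Y_k=(0,|d_k|)$. Put $q=Q(k+1)$. Up to a countable set, $Y_k$ is the union of $(z_q,|d_k|)$ and the intervals $A_i$ with $i>q$. By \eqref{eq:basic}, $F$ maps $(z_q,|d_k|)$ diffeomorphically onto $Y_{k+1}$, and it maps $A_i$ diffeomorphically onto $Y_{Q(i)}$.

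Choose $x$ uniformly in an initial interval $Y_k$, and call $k$ the initial {\em state}. If the state at time $u$ is $k$, the next state is $k+1$ when $F^u(x)>z_q$, and it is $Q(i)$ when $F^u(x)\in A_i$ with $i>q$. Call the second kind of move a {\em jump}. The set of points with prescribed first $u$ moves is an interval, and $F^u=\pm f^s$ maps it diffeomorphically onto $Y_k$, where $k$ is the current state. So when $k$ is large, the conditional law of $F^u(x)$ is a multiple of a measure $\mu$ which satisfies \eqref{eq:K} on $Y_k$.

\begin{lem}\label{lem:jump}
A jump lowers the depth of the state by at most $2$. There is an absolute constant $C$ such that the following holds for large $n$ and $j\ge2$. Conditionally on the past and on a jump from a state of depth $n$ or $n+1$, the new depth is at least $n+j$ with probability at least $2p_{n,j}$, where
$$p_{n,j}=\tfrac12\exp\big(-C\Theta(s_{n+2,7})-\Theta(s_{n+j+1,j+3})\big).$$
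\end{lem}
\begin{proof}
Let $k$ be the state and $q=Q(k+1)$. For $i>q$ we have $h(Q(i))\ge h(i)-1\ge h(k)-2$, which is the first claim.

The new depth is at least $n+j$ if $F^u(x)<y:=z_{k_{n+j+1}}$. Here $y<Z=z_q$. Apply \eqref{eq:K} to the points $0,y,Z,D$. The conditional probability of this event is
$$\frac{\mu[0,y]}{\mu[0,Z]}\ge\frac{\nu_D[0,y]}{4\nu_D[0,Z]}=\frac{y(D-Z)}{4Z(D-y)}=\frac{E(\delta_k)}{4E(t(y)-\tau_k)}.$$
Since $\tau_k>t_{q-1}\ge t_{k_{n-2}}$, we have $t(y)-\tau_k\le s_{n+j+1,j+3}$. Since $J_{k+1}\subset[k_{n-4},k_{n+2}]$, we have $b_{k+1}\le s_{n+2,7}$. The lemma follows from \eqref{eq:delta} and $E\le e^\Theta$.
\end{proof}

The next lemma provides the increments of a superharmonic function for the walk.

\begin{lem}\label{lem:potential}
There is $\ell_0=\ell_0(C_0)$ such that the following holds for $\ell\ge\ell_0$. For each large $n_0$ there is $n_1>n_0$ such that, for every $N>n_1$, there is a finitely supported non-negative sequence $(v_n)_{n\ge n_0}$ with
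\begin{equation}\label{eq:v}
v_n=\sum_{j\ge2}p_{n,j}v_{n+j}\quad\text{for }n_0\le n<N,
\end{equation}
and with $\sum_{n>n_0}v_n\ge1$ and $\sum_{n>n_1}v_n\le1/2$.
\end{lem}
\begin{proof}
Let $K\ge4$. For $2\le j\le K$ put $\pi_j=1/(Hj\log j)$, where $H=\sum_{j=2}^K1/(j\log j)$, and define
$$\beta_n=\sum_{j=2}^K\pi_j\log(p_{n,j}/\pi_j).$$
Suppose $C_0(K+3)\log\ell\le\ell$. By Lemma~\ref{lem:average}, the lower limit of the averages of $\beta_n$ is at least
$$\sum_{j=2}^K\pi_j\big(\log(Hj\log j)-\log2-C\gamma_7-\gamma_{j+3}\big)\ge\log H-C_3.$$
As $H\to\infty$ with $K$, we can fix $K=K(C_0)$ so that this is at least $3$.

For $n\le m-2$, \eqref{eq:hyp} gives
$$\log(1/p_{n,m-n})\le C\Theta(t_{k_{m+1}})\le C\log(2+\ell)+CC_0(m+1)\frac{\log\ell}{\ell}.$$
So we can choose $\ell_0(C_0)$ such that for $\ell\ge\ell_0$ the assumption above on $K$ holds and, for large $m$,
\begin{equation}\label{eq:end}
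p_{n,m-n}\ge e^{-m/K}\quad\text{whenever }m-K-1\le n\le m-2.
\end{equation}

Given $N$, set $v_n=1$ for $N\le n\le N+K$ and $v_n=0$ for larger $n$. Define $v_n$ for $n_0\le n<N$ by \eqref{eq:v}. Then rescale so that $\max\{v_n:n_0\le n<n_0+K\}=1$. Since $v_{n_0}\le\sum_{n>n_0}v_n$, the last sum is at least $1$.

Let $u_n=\log v_n$. By Jensen's inequality, $u_n\ge\beta_n+\sum_j\pi_ju_{n+j}$ for $n<N$. Put
$$\Pi_i=\sum_{j>i}\pi_j,\qquad\Phi_n=\sum_{i=0}^{K-1}\Pi_iu_{n+i}.$$
Then $\Phi_{n_0}\le0$ and
$$\Phi_n-\Phi_{n+1}=u_n-\sum_j\pi_ju_{n+j}\ge\beta_n.$$
Hence there is $m_0$, independent of $N$, such that $\Phi_{m-K-1}\le-2m$ for $m_0\le m\le N$. Enlarging $m_0$, we may also assume \eqref{eq:end} for these $m$. By \eqref{eq:v}, every $u_n$ occurring in $\Phi_{m-K-1}$ is then at least $u_m-m/K$. As $\sum_i\Pi_i\le K$, we obtain $u_m\le-m/K$.

For $N<m\le N+K$ we have $u_m=u_N$. So if $N\ge m_0$, then $v_m\le e^{1-m/K}$ for all $m\ge m_0$. It remains to take $n_1\ge m_0$ with $\sum_{m>n_1}e^{1-m/K}\le1/2$.
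\end{proof}

\begin{proof}[Proof of part {\rm(ii)} of the Reduced Main Theorem]
Take $n_0,n_1,N$ and $(v_n)$ as in Lemma~\ref{lem:potential}, and put $V(n)=\sum_{m>n}v_m$. Start the walk at the state $k_{n_1}$, and stop it when the depth is at most $n_0$ or at least $N$.

We claim that $V$ of the depth is a supermartingale. A move from $k$ to $k+1$ does not increase it. Consider a jump from a state of depth $n$, where $n_0<n<N$, and let $n'\ge n-2$ be the new depth. Conditionally on the past and on the jump,
$$\mathbb E\,V(n')\le V(n)+v_{n-1}+v_n-\sum_{m>n}v_m\,\mathbb P(n'\ge m).$$
By Lemma~\ref{lem:jump} and \eqref{eq:v}, the last sum is at least $2v_{n-1}$ and also at least $2v_n$. This proves the claim.

So the walk stops at a depth at most $n_0$ with probability at most $V(n_1)/V(n_0)\le1/2$. Letting $N\to\infty$, we see that for at least half of the points $x\in Y_{k_{n_1}}$ the depth always exceeds $n_0$.

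The $F$-orbit of such a point meets only intervals $A_i$ with $i\ge k_{n_0}$. So each $f^s(x)$, $s\ge1$, lies in an interval $f^u([0,z_{i-1}])$ with $i\ge k_{n_0}$ and $0<u\le S_i$. This interval contains $f^u(0)$ and is mapped by $f^{S_i-u}$ onto the interval between $d_i$ and $d_{Q(i)}$. By the contraction principle it is as short as we like when $n_0$ is large.

Thus a set of orbits of positive measure stays in an arbitrarily small neighborhood of the Cantor set $\omega(0)$. These orbits are not dense in $[f^2(0),f(0)]$. By the dichotomy recalled in the introduction, $\omega(0)$ is a wild attractor.
\end{proof}

\section{Appendix: Few children and no wild attractor}
We prove Theorem~\ref{thm:children}. Let $p_1=10$ and $p_{m+1}=p_m+2m+4$. Put $Q(k)=\max(k-3,0)$ for $k<p_1$, and
$$Q(p_m+i)=p_m+\min(i-3,\ 2m+3-i)\qquad\text{for }0\le i\le2m+3.$$
On the block $[p_m,p_{m+1}-1]$, the map $Q$ first follows $k-3$ and then descends by unit steps to $p_m$.

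\begin{lem}
$Q$ is a regular kneading map which fails condition {\rm(3)}.
\end{lem}
\begin{proof}
We have $Q(k)\le\max(k-3,0)$ and $Q(k+1)\ge Q(k)-1$, so \eqref{eq:reg} holds for $k\ge6$. By Hofbauer's criterion \cite{HK,BB}, $Q$ is a kneading map if
$$(Q(k+j))_{j\ge1}\succeq(Q(Q^2(k)+j))_{j\ge1}$$
in the lexicographic order for all $k\ge1$. For $k\ge6$ this follows from \eqref{eq:reg}. For $k\le5$ it holds because the right side begins with $0,0,0$, while $Q(k+3)>0$. Since $Q(k+1)<k$ for all $k\ge1$, it is non-renormalizable. Clearly $Q(k)\to\infty$.

Finally, $Q_*(p_{m+1}-1)\le p_m$ and $Q_*(p_m)<p_m$. So $h(p_{m+1}-1)\le h(p_m-1)+2$, and $h(p_m)=O(m)$. But $P_0(p_m)=p_m\ge m^2$.
\end{proof}

Put $I_k=[Q(Q^2(k)+1),Q(k+1)]$.

\begin{lem}\label{lem:overlap}
Each positive integer is a value of $Q$ at most twice, and lies in a bounded number of the ranges $I_k$.
\end{lem}
\begin{proof}
The first claim is clear. Let $k$ lie in the $m$-th block, $m\ge3$. If $Q(k)\ge p_m+3$, then $I_k\subset[Q(k)-5,Q(k)+1]$. There are at most nine other $k$ in the block, and for these $I_k\subset[p_{m-2},p_{m+1}]$.
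\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:children}]
By the Main Theorem, no $f\in\cA$ with kneading map $Q$ has a wild attractor. All these maps are topologically conjugate, so it suffices to bound the number of children for one of them.

Let the nice interval $T$ have a child with transition time $s$. Then $0$ and $f^s(0)$ lie in $T$, and $T\subset f^{s-1}(H_s)$. Let $r$ and $|\beta|$ be the moduli of the endpoints of $T$ and of $f^{s-1}(H_s)$ on the side of $f^s(0)$. Then
\begin{equation}\label{eq:child}
0\in f^{s-1}(H_s),\qquad|f^s(0)|<r\le|\beta|.
\end{equation}
Since $T$ has only two endpoints, it is enough to bound, uniformly in $r$, the number of large $s$ satisfying \eqref{eq:child}. Define $v$ by $z_v<r\le z_{v-1}$.

{\em Case 1.} $s=S_k$. Then $\beta=d_{Q^2(k)}$, so $v\in I_k$ by \eqref{eq:basic}.

{\em Case 2.} $S_k<s<S_{k+1}$. The interval $f^{s-1}(H_s)$ is the image of the maximal interval around $d_k$, between $0$ and $d_{Q^2(k)}$, on which $f^{s-S_k}$ is monotone. It contains $0$ only if $s=S_k+S_i$ with $|d_k|<z_i<|d_{Q^2(k)}|$. In that case $i\in I_k$ and $\beta=d_i$. Moreover,
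$$|f^s(0)|=|f^{S_i}(d_k)|>z_{Q(i+1)+1}.$$
This follows from \eqref{eq:basic} if $i\le Q(k+1)-2$, and from \eqref{eq:xprime} for the index $k+1$ if $i=Q(k+1)-1$. Hence $Q(i+1)\in\{v-1,v\}$.

By Lemma~\ref{lem:overlap}, a given $v$ allows a bounded number of $k$ in Case 1 and a bounded number of pairs $(i,k)$ in Case 2. This completes the proof.
\end{proof}

\end{document}
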